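\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\title{Odd-degree subvarieties of intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\KK{\mathcal K}
\newcommand\OO{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\renewcommand\phi\varphi
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\codim{codim}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand\thetheorem{\Alph{theorem}}

\begin{document}

\maketitle

\begin{abstract}
We show that an intersection of any number of quadrics contains a $j$-dimensional subvariety of odd degree exactly when the generic quadric of the linear system contains a $j$-plane.  We find the largest such $j$ for a very general intersection of $k$ quadrics of large dimension, and show that it is a vanishing fraction of the dimension if $k$ grows like a power of the dimension.  We deduce that a very general intersection of four or more quadrics, of dimension at least five, violates the integral Hodge conjecture, with exactly one exception.
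\end{abstract}

\section{Introduction}

A smooth complex quadric contains linear spaces of half its dimension, rounded down.  They give rise to its spinor bundles, and together with the hyperplane class they generate its integral cohomology.  An intersection of two quadrics still contains such linear spaces \cite{reid}.  On a general intersection $X$ of $k$ quadrics in $\PP^{N-1}$, however, the linear spaces stop at dimension about $2N/(k+2)$.  The Lefschetz theorem provides a class of degree 1 in $H_{2j}(X,\ZZ)$ for every $j < \frac12 \dim X$, and the integral Hodge conjecture predicts that it is algebraic.  Since $X$ has degree $2^k$, this amounts to asking for a $j$-dimensional subvariety of odd degree.

Addington \cite{addington_spinor} built a spinor sheaf from any linear space on any quadric, in order to study a moduli problem on the intersection of four quadrics \cite{addington_four}, and Cheng and Olander \cite{cheng_olander} have studied the moduli of these sheaves in general families.  To carry out the construction over the generic point of a linear system one needs a linear space on the generic quadric, defined over the function field of the system.  For pencils, Amer \cite{amer} and Brumer \cite{brumer} compared such linear spaces with those on $X$, and the link with subvarieties of odd degree is in \cite[Appendix]{hassett_tschinkel}.  For larger systems, Colliot-Th\'el\`ene and Levine \cite{ct_levine} proved an analogue for zero-cycles.

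We extend these results to every dimension and every number of quadrics: $X$ has a $j$-dimensional subvariety of odd degree if and only if the generic quadric contains a $j$-plane.  For very general $X$ we then prove the following.
\begin{itemize}
\item If $k \ge 2$ and $N \ge k \cdot 2^{k-2}$, the largest dimension of a subvariety of odd degree is exactly
\[ \left\lceil \tfrac12 (N - 2^{k-1}) \right\rceil - 1. \]
\item If $k \ge N^\varepsilon$ and $N$ is large, the degree of every subvariety of dimension at least $N^{1-\delta}$ is divisible by a power of 2 that is at least $N^\delta$.  Here $\delta > 0$ depends only on $\varepsilon$.
\item If $k \ge 3$ and $\dim X \ge 5$, the integral Hodge conjecture holds for $X$ if and only if $k=3$ or $X$ is an intersection of four quadrics in $\PP^{10}$.
\end{itemize}

The first counterexamples to the integral Hodge conjecture were the torsion classes of Atiyah and Hirzebruch \cite{atiyah_hirzebruch}.  Koll\'ar \cite{kollar} found non-torsion ones on hypersurfaces of large degree, by a degeneration argument whose outline we follow.  Blowing these up gives rational examples \cite{soule_voisin}, and Schreieder \cite{schreieder} gave unirational ones using quadric bundles modeled on Pfister forms.  The published examples that we know among complete intersections in projective space are of general type; on the Fano case see \cite[Rem.~5.3]{voisin_fano} and \cite{montero_rosas}.  Ours are Fano as soon as $N > 2k$, beginning with the fivefold cut out by four quadrics in $\PP^9$.

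In \S\ref{construction} we construct cycles of odd degree from linear spaces on the generic quadric and prove the converse.  In \S\ref{dependence} we let the quadrics vary.  In \S\ref{pfister} we prove the first statement above, in \S\ref{torus} the second, and in \S\ref{hodge} the third.  We do not find the exact threshold when $k \ge 5$ and $N < k \cdot 2^{k-2}$, and we find the exact index of the algebraic classes only in part of the range where they fail to generate.

\section{The Construction}\label{construction}

In this section $K$ is any field of characteristic different from 2.  A subvariety is an integral closed subscheme.

Let $q$ be a quadratic form over a field $L \supset K$, possibly degenerate.  A subspace is \emph{isotropic} if $q$ vanishes identically on it, and $q$ is \emph{anisotropic} if it has no non-trivial zero.  Let $\iota(q)$ be the largest dimension of an isotropic subspace.  By Witt's theorem there are coordinates in which
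\begin{equation}\label{witt}
q = q_0 + x_1 y_1 + \dotsb + x_i y_i,
\end{equation}
where $q_0$ is an anisotropic form in further variables and some number $r$ of the coordinates do not appear, and for any such expression $\iota(q) = i + r$.

We will use Springer's theorem \cite{springer} that an anisotropic form stays anisotropic over every finite extension of odd degree, and the following familiar fact.

\begin{lemma}\label{laurent}
If $\phi$ and $\psi$ are anisotropic over $L$ then $\phi \perp t\psi$ is anisotropic over $L((t))$.  Hence a diagonal form whose coefficients are distinct square-free monomials in $t_1, \dotsc, t_n$ is anisotropic over $L((t_1))\dotsm((t_n))$.
\end{lemma}
\begin{proof}
On a non-zero vector, $\phi$ takes a non-zero value of even order in $t$, and $t\psi$ one of odd order.  The second statement follows by induction on $n$.
\end{proof}

Now let $q_1, \dotsc, q_k$ be quadratic forms on an $N$-dimensional $K$-vector space $V$, and let $X \subset \PP V$ be the scheme they define.  We do not assume that $X$ is smooth or of the expected dimension.  Let $P = \PP^{k-1}$, with coordinates $\chi_1, \dotsc, \chi_k$ and function field $F$.  The \emph{generic quadric} is given by the form $\sum (\chi_a/\chi_1)\, q_a$ over $F$.

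\begin{proposition}\label{criterion}
For each $j \ge 0$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ contains a $j$-dimensional subvariety of odd degree.
\item[(b)] For every field $L \supset K$, every $L$-linear combination $q$ of $q_1, \dotsc, q_k$ has $\iota(q) > j$.
\item[(c)] The generic quadric contains a $j$-plane defined over $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
The implication from (a) to (b) is a standard consequence of Springer's theorem.  Let $Z \subset X$ be the subvariety, write $q$ as in \eqref{witt}, and suppose that $i + r \le j$.  Over $L' = L(t_1, \dotsc, t_i)$, consider the $i$ hyperplanes $y_s = t_s x_s$ and the $r$ hyperplanes given by the coordinates that do not appear in $q$.  On their intersection $\Lambda$ the form is
\[ q_0 + t_1 x_1^2 + \dotsb + t_i x_i^2, \]
which is anisotropic by Lemma \ref{laurent}.  Intersecting $Z_{L'}$ with these hyperplanes and $j - i - r$ others, in the sense of \cite[\S2.3]{fulton}, we get a zero-cycle of degree $\deg Z$ supported on $Z_{L'} \cap \PP\Lambda$.  One of its points has odd degree over $L'$, and $q$ vanishes there, contradicting Springer's theorem.

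That (b) implies (c) is clear.

Suppose that (c) holds.  Let $\mathcal Q \subset \PP V \times P$ be the universal quadric $\sum \chi_a q_a = 0$, and let $\mathcal Z \subset \mathcal Q$ be the closure of the $j$-plane, so $\dim \mathcal Z = j + k - 1$.  Let $h$ and $H$ be the hyperplane classes of $\PP V$ and $P$, and put
\[ \gamma = H^{k-1} - 2h H^{k-2} + 4h^2 H^{k-3} - \dotsb + (-2h)^{k-1}. \]
Over $\PP V \setminus X$ we have an exact sequence of vector bundles
\[ 0 \to \KK \to \OO^k \xrightarrow{(q_1, \dotsc, q_k)} \OO(2) \to 0, \]
and the part of $\mathcal Q$ lying over $\PP V \setminus X$ is the bundle $\PP\KK$ of lines in $\KK$.  Since $c(\KK) = 1/(1+2h)$, the restriction of $\gamma$ to $\PP\KK$ is the top Chern class of $\KK \otimes \OO(H)$.  This bundle has a tautological section that vanishes nowhere, so the class $\gamma \cap [\mathcal Z] \in \CH_j(\mathcal Q)$ restricts to zero on $\PP\KK$.  By the exact sequence
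\[ \CH_j(X \times P) \to \CH_j(\mathcal Q) \to \CH_j(\PP\KK) \to 0 \]
it comes from a cycle on $X \times P$.  Push that cycle forward to $X$.  The result has degree
\[ \int_{\mathcal Z} h^j \gamma \equiv \int_{\mathcal Z} h^j H^{k-1} \pmod 2, \]
and the right-hand side is 1 because the generic fiber of $\mathcal Z \to P$ is a $j$-plane.  So one of its components has odd degree.
\end{proof}

Let $t(X)$ be the value of $\iota$ on the generic quadric.  Then $X$ has subvarieties of odd degree in the dimensions $0 \le j < t(X)$ and in no others.

\begin{proposition}\label{lang}
If $K$ is algebraically closed then $t(X) \ge \frac12(N - 2^{k-1})$.
\end{proposition}
\begin{proof}
By the Tsen--Lang theorem \cite{lang}, an anisotropic form over $F$ has at most $2^{k-1}$ variables.  So in \eqref{witt} we have $2i + r \ge N - 2^{k-1}$.
\end{proof}

\noindent The spinor sheaf attached in \cite{addington_spinor} to an isotropic subspace $W$ has rank $2^{\codim W - 2}$, so the smallest one that this construction yields over $F$ has rank $2^{N - t(X) - 2}$.  If $N$ is even, the generic quadric is smooth, and $t(X) < N/2$, then its even Clifford algebra is Morita equivalent to that of $q_0$, so its index divides $2^{N/2 - t(X) - 1}$.  In particular a subvariety of odd degree and dimension $N/2 - 2$ kills the Brauer class.  For three quadrics in $\PP^5$ this agrees with Mukai's criterion for a moduli space to be fine \cite{mukai}.

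\section{Dependence on the Quadrics}\label{dependence}

From now on we work over $\CC$ unless we say otherwise.  To restrict the degrees of subvarieties on a very general intersection, it is enough to do so on a single one, however singular.  This is Koll\'ar's principle \cite{kollar}; for its use in mixed characteristic see \cite{totaro}.

\begin{proposition}\label{specialize}
Fix $j$ and $d$, and consider the property that every $j$-dimensional subvariety has degree divisible by $d$.
\begin{itemize}
\item If it holds for one intersection of $k$ quadrics in $\PP^{N-1}$ then it holds for a very general one.
\item If $q_1, \dotsc, q_k$ have integer coefficients and it holds for their intersection over $\overline\FF_p$ then it holds for their intersection over $\CC$.
\end{itemize}
\end{proposition}
\begin{proof}
The property fails if and only if the intersection contains a closed subscheme of dimension $j$ whose degree is not divisible by $d$.  Such subschemes have countably many possible Hilbert polynomials.  Since the Hilbert scheme is proper over $\ZZ$, each of these polynomials contributes a closed subset of the affine space over $\ZZ$ that parametrizes $k$-tuples of quadratic forms.  Both statements follow.
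\end{proof}

Let $t(N,k)$ be the minimum of $t(X)$ over all intersections of $k$ quadrics in $\PP^{N-1}$.  By Proposition \ref{specialize}, it is the value of $t(X)$ for very general $X$.

\begin{proposition}\label{monotone}
We have
\begin{align*}
t(N,k) &\le t(N+1,k), \\
t(N+1,k+1) &\le t(N,k), \\
t(N+2,k) &\le t(N,k) + 1.
\end{align*}
\end{proposition}
\begin{proof}
For the first, a subvariety of a hyperplane section of $X$ is a subvariety of $X$.  For the second, add a new variable $x$ and the equation $x^2 = 0$, which does not change the underlying set.  For the third, add two new variables $x$ and $y$ and replace $q_1$ with $q_1 + xy$.  This adds a hyperbolic plane to the generic quadric, so it raises $\iota$ by one.
\end{proof}

\section{Pfister Forms}\label{pfister}

The Tsen--Lang bound is attained by a Pfister form, the diagonal form whose coefficients are all the square-free monomials.  Its coefficients are not linear, so it is not the generic quadric of a linear system.  In this section we show that it becomes one after adding hyperbolic planes.  The device is the weighted adjacency matrix of an odd cycle, which is also used to find symmetric determinantal representations \cite{gkkp}.

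For a subset $S = \{ a_1 < \dotsb < a_\ell \}$ of $\{1, \dotsc, k\}$ with $\ell$ odd, let $\chi_S = \chi_{a_1} \dotsm \chi_{a_\ell}$ and
\[ q_S = \chi_{a_1} x_1 x_2 + \chi_{a_2} x_2 x_3 + \dotsb + \chi_{a_\ell} x_\ell x_1. \]
When $\ell = 1$ this is $\chi_{a_1} x_1^2$.

\begin{lemma}\label{cycle}
Let $K$ be algebraically closed of characteristic different from 2.  Over $K(\chi_1, \dotsc, \chi_k)$, the form $q_S$ is the sum of $(\ell-1)/2$ hyperbolic planes and the one-dimensional form $\langle \chi_S \rangle$.
\end{lemma}
\begin{proof}
We may assume that $\ell \ge 3$.  An odd cycle has no perfect matching, so the only permutations that contribute to the Hessian determinant of $q_S$ are the two rotations by one step.  Thus the determinant is $2\chi_S$, and $q_S$ is non-degenerate.  The basis vectors numbered $2, 4, \dotsc, \ell-1$ span an isotropic subspace, so $(\ell-1)/2$ hyperbolic planes split off.  What remains is one-dimensional and can be read from the determinant, since constants are squares.
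\end{proof}

\begin{proposition}\label{subsets}
If $S_1, \dotsc, S_b$ are distinct subsets of $\{1, \dotsc, k\}$ of odd cardinality and $N = |S_1| + \dotsb + |S_b|$, then $t(N,k) \le \frac12(N - b)$.
\end{proposition}
\begin{proof}
The orthogonal sum $q = q_{S_1} \perp \dotsb \perp q_{S_b}$ is linear in the $\chi_a$, so we can write $q = \sum \chi_a q_a$, where the $q_a$ are forms in $N$ variables with integer coefficients.  By Lemma \ref{cycle}, $q$ is the sum of $\frac12(N-b)$ hyperbolic planes and $\langle \chi_{S_1}, \dotsc, \chi_{S_b} \rangle$, and the latter is anisotropic by Lemma \ref{laurent}.  Thus $\iota(q) = \frac12(N-b)$.  Now apply Proposition \ref{criterion}.
\end{proof}

For example, the sets $\{1\}$, $\{2\}$, $\{3\}$, $\{4\}$, $\{1,2,3\}$, $\{1,2,4\}$ give four quadrics in $\PP^9$,
\begin{equation}\label{fivefold}
\begin{aligned}
q_1 &= z_1^2 + x_1 x_2 + y_1 y_2 &\qquad q_3 &= z_3^2 + x_3 x_1 \\
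q_2 &= z_2^2 + x_2 x_3 + y_2 y_3 & q_4 &= z_4^2 + y_3 y_1,
\end{aligned}
\end{equation}
whose intersection contains no surface of odd degree.  The proof works equally well over $\overline\FF_p$ for any odd prime $p$.

\begin{theorem}\label{exact}
If $k \ge 2$ and $N \ge k \cdot 2^{k-2}$ then
\[ t(N,k) = \left\lceil \tfrac12 (N - 2^{k-1}) \right\rceil. \]
That is, a very general intersection of $k$ quadrics in $\PP^{N-1}$ contains a $j$-dimensional subvariety of odd degree if and only if $2j < N - 2^{k-1}$.
\end{theorem}
\begin{proof}
The lower bound is Proposition \ref{lang}.  There are $2^{k-1}$ subsets of odd cardinality, and each element lies in half of them, so their cardinalities add up to $N_0 = k \cdot 2^{k-2}$.  Proposition \ref{subsets} gives the upper bound for $N = N_0$.  The third inequality of Proposition \ref{monotone} gives it when $N - N_0$ is even, and then the first gives it when $N - N_0$ is odd.
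\end{proof}

For four quadrics we can also handle small $N$.  We need the fact \cite[Thm.~2.1]{debarre_manivel} that an intersection of $k$ quadrics in $\PP^{N-1}$ contains an $r$-plane whenever
\[ (r+1)(N-1-r) \ge k \tbinom{r+2}2 \qquad \text{and} \qquad N - 1 \ge 2r + k. \]

\begin{proposition}\label{four}
If $5 \le N \le 16$ then $t(N,4) = \lceil \frac13 (N-4) \rceil$.
\end{proposition}
\begin{proof}
There is an $r$-plane if $N \ge 3r+5$, which gives the lower bound.  Applying Proposition \ref{subsets} to the four singletons and $c$ of the four triples, we get $t(4+3c,4) \le c$ for $c \le 4$.  With the first inequality of Proposition \ref{monotone} this gives the upper bound.
\end{proof}

In \S\ref{hodge} we will need one more example, in which the coefficients are not algebraically independent.

\begin{proposition}\label{five}
We have $t(12,5) \le 2$.
\end{proposition}
\begin{proof}
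Over $L = \CC((\alpha))((\beta))((u))$, let $q$ be the sum of the forms
\begin{gather*}
z_1^2 + \alpha z_2^2 + \beta z_3^2 + \alpha\beta z_4^2 + u z_5^2, \\
(x_1 + \alpha x_2)(x_3 + \beta x_4) + u(x_1 x_2 + x_3 x_4), \\
\alpha y_1 y_2 + \beta y_2 y_3 + u y_3 y_1.
\end{gather*}
It is a linear combination of five complex forms in twelve variables, with coefficients $1, \alpha, \beta, \alpha\beta, u$.  In the coordinates $v = x_1 + \alpha x_2$ and $w = x_3 + \beta x_4$ the second line becomes
\[ -u\alpha \Big( x_2 - \frac{v}{2\alpha} \Big)^2 - u\beta \Big( x_4 - \frac{w}{2\beta} \Big)^2 + \Big( \frac{u}{4\alpha} v^2 + vw + \frac{u}{4\beta} w^2 \Big). \]
The last term has discriminant $1 - u^2/(4\alpha\beta)$, which is a non-zero square in $L$, so it is a hyperbolic plane.  By Lemma \ref{cycle} the third line is the sum of a hyperbolic plane and $\langle u\alpha\beta \rangle$.  So $q$ is the sum of two hyperbolic planes and
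\[ \langle 1, \alpha, \beta, \alpha\beta, u, u\alpha, u\beta, u\alpha\beta \rangle, \]
which is anisotropic by Lemma \ref{laurent}.  Thus $\iota(q) = 2$, and we apply Proposition \ref{criterion}.
\end{proof}

\section{Torus Actions}\label{torus}

A single quadric can only detect whether a degree is even.  To see higher powers of 2, and to reach subvarieties of much smaller dimension, we degenerate to an intersection with an action of a torus and cut it with a linear space that is invariant under the 2-torsion subgroup.  Bounding degrees of points by means of a finite abelian group action is a standard technique in the theory of essential dimension; see \cite{reichstein_youssin}.

Let $T = \mathbb G_m^n$ act diagonally on $V$.  Suppose that $V = \bigoplus_b V_b$, where each $V_b$ is a coordinate subspace all of whose weights have the same class $\theta_b \in (\ZZ/2)^n$.

\begin{proposition}\label{orbits}
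Let $X \subset \PP V$ be a $T$-invariant closed subscheme.  Let $\Lambda_b \subset V_b$ be any subspaces, and let $\Lambda = \bigoplus \Lambda_b$.  Suppose that at every point of $X \cap \PP\Lambda$, the classes $\theta_b$ of the non-zero components take at least $2^s$ different values.  Then every subvariety of $X$ of dimension at least $\codim \Lambda$ has degree divisible by $2^s$.
\end{proposition}
\begin{proof}
Let $L = \CC((t_1))\dotsm((t_n))$, and let $\nu: L^\times \to \ZZ^n$ be its usual valuation.  It is Henselian with residue field $\CC$, so it extends uniquely to $\overline L$, again with residue field $\CC$, and for any finite extension $E$ of $L$ we have
\[ [E:L] = [\nu(E^\times) : \ZZ^n]. \]
Let $\tau = (\sqrt{t_1}, \dotsc, \sqrt{t_n}) \in T(\overline L)$.  On each $V_b$ it acts as a scalar times a matrix with entries in $L$, so the subspace $\tau\Lambda$ is defined over $L$.

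We claim that every closed point of $X_L \cap \PP(\tau\Lambda)$ has degree divisible by $2^s$.  Let $E \subset \overline L$ be its residue field, and let $v \in V \otimes E$ represent it.  Write
\[ v = c \cdot \tau v', \]
where $c \in \overline L^\times$ and the coordinates of $v'$ lie in the valuation ring of $\overline L$, at least one being a unit.  Since $X$ is $T$-invariant, $v'$ gives an $\overline L$-point of $X \cap \PP\Lambda$.  This scheme is defined over $\CC$, so the reduction of $v'$ is a complex point of it.  By hypothesis, then, the weights of those coordinates of $v'$ that are units fall into at least $2^s$ classes modulo 2.  If $w$ is such a weight then the corresponding coordinate of $v$ has valuation $\nu(c) + w/2$.  Taking differences, we find at least $2^s$ elements of $\nu(E^\times)/\ZZ^n$ that are killed by 2.  So the order of this group is divisible by $2^s$, as claimed.

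Now let $Z \subset X$ be a subvariety with $\dim Z \ge \codim \Lambda$.  Intersecting $Z_L$ with $\codim\Lambda$ hyperplanes that define $\PP(\tau\Lambda)$, and with as many more as are needed, we get a zero-cycle of degree $\deg Z$ supported on $X_L \cap \PP(\tau\Lambda)$.
\end{proof}

We will take each $V_b$ to have a basis indexed by the vertices of a cube, and use Kleitman's theorem \cite{kleitman}: if $2\rho < \ell$, a subset of $\{\pm1\}^\ell$ with more than $\sum_{i \le \rho} \binom\ell i$ elements contains two that differ in more than $2\rho$ places.

\begin{proposition}\label{cube}
Let $g \ge 2$ be an integer, let $\ell$ be a positive multiple of $2g$, and let $N = (2 \cdot 8^g)^\ell$.  There is an intersection of at most $64^\ell$ quadrics in $\PP^{N-1}$ on which every subvariety of dimension at least $N e^{-\ell/(2g^2)}$ has degree divisible by $2^\ell$.
\end{proposition}
\begin{proof}
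Let $C = 8^g$ and $B = \{1, \dotsc, C\}^\ell$.  Take $N$ coordinates $x_{b,\sigma}$, where $b \in B$ and $\sigma \in \{\pm1\}^\ell$, and let $V_b$ be the coordinate subspace with first index $b$.  Let $T$ be the torus whose character lattice has a basis $e_{i,c}$, where $1 \le i \le \ell$ and $1 \le c \le C$, and give $x_{b,\sigma}$ the weight
\[ \sigma_1 e_{1,b_1} + \dotsb + \sigma_\ell e_{\ell,b_\ell}. \]
Its class $\theta_b$ modulo 2 depends only on $b$, and it determines $b$.

Let $2\rho = \ell - \ell/g$.  Call $\sigma$ and $\sigma'$ \emph{distant} if they differ in more than $2\rho$ places, that is, if the set $I$ of places where they agree has fewer than $\ell/g$ elements.  Choose distinct non-zero numbers $\lambda_b \in \CC$.  For each distant pair $(\sigma,\sigma')$, each $u \in \{1, \dotsc, C\}^I$, and each integer $0 \le r < 2^\ell$, take the quadric
\begin{equation}\label{cube_quadrics}
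\sum_{b\,:\ b|_I = u} \lambda_b^r \, x_{b,\sigma} \, x_{b,\sigma'} = 0.
\end{equation}
There are at most $4^\ell \cdot C^{\ell/g} \cdot 2^\ell = 64^\ell$ of these.  Every term of \eqref{cube_quadrics} has weight $2\sum_{i \in I} \sigma_i e_{i,u_i}$, so their intersection $X$ is $T$-invariant.

Let $a = \sum_{i \le \rho} \binom\ell i$.  Hoeffding's inequality gives $a \le 2^\ell e^{-\ell/(2g^2)}$.  Let $\Lambda_b \subset V_b$ be a general subspace of codimension $a$, so every non-zero vector in $\Lambda_b$ has more than $a$ non-zero coordinates.  Then
\[ \codim \Lambda = C^\ell a \le N e^{-\ell/(2g^2)}. \]
At a point of $X \cap \PP\Lambda$, choose a $b$ whose component is not zero.  By Kleitman's theorem there is a distant pair with $x_{b,\sigma}\, x_{b,\sigma'} \ne 0$.  The $2^\ell$ equations \eqref{cube_quadrics} for this pair and $u = b|_I$ form a Vandermonde system in the products $x_{b',\sigma}\, x_{b',\sigma'}$.  Since one of these products is non-zero, more than $2^\ell$ of them are.  So the point has more than $2^\ell$ non-zero components, and Proposition \ref{orbits} applies.
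\end{proof}

\begin{theorem}\label{many}
For every $\varepsilon > 0$ there is a $\delta > 0$ with the following property.  If $N$ is large enough and $k \ge N^\varepsilon$, there is an integer $\ell$ with $2^\ell \ge N^\delta$ such that on a very general intersection of $k$ quadrics in $\PP^{N-1}$, every subvariety of dimension at least $N^{1-\delta}$ has degree divisible by $2^\ell$.
\end{theorem}
\begin{proof}
Fix an integer $g \ge \max(2, 4/\varepsilon)$, and put $D = 2 \cdot 8^g$ and $\delta = 1/(4g^2 \ln D)$.  Let $\ell$ be the least positive multiple of $2g$ for which $N' := D^\ell$ is at least $N$, so $N' \le D^{2g} N$.  Then for large $N$ we have
\[ 64^\ell \le (N')^{\varepsilon/2} \le N^\varepsilon, \qquad
N' e^{-\ell/(2g^2)} = (N')^{1-2\delta} \le N^{1-\delta}, \qquad
2^\ell \ge (N')^\delta \ge N^\delta. \]
Take the quadrics in $\PP^{N'-1}$ given by Proposition \ref{cube}, restrict them to a $\PP^{N-1}$, and add more until there are $k$.  This only shrinks their intersection, so the conclusion holds for it.  Now apply Proposition \ref{specialize}.
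\end{proof}

\noindent The form of the bound on the dimension cannot be improved: if $\varepsilon < 1$ and $k$ is about $N^\varepsilon$, then $X$ contains linear spaces of dimension about $2N^{1-\varepsilon}$.

\section{The Integral Hodge Conjecture}\label{hodge}

Let $X$ be a smooth complete intersection of $k$ quadrics in $\PP^{N-1}$, of dimension $m = N - k - 1$.  The integral Hodge conjecture for $X$ says that for every $c$, each class of type $(c,c)$ in $H^{2c}(X,\ZZ)$ is the class of an algebraic cycle.

By the Lefschetz theorem and Poincar\'e duality, $H^*(X,\ZZ)$ is torsion-free, and below the middle degree it is generated by powers of the hyperplane class $h$.  Above the middle degree, that is, for $2j < m$, the degree map
\[ H^{2m-2j}(X,\ZZ) \cong H_{2j}(X,\ZZ) \to \ZZ \]
is an isomorphism, and every class is a Hodge class.  The algebraic classes form a subgroup whose index $d_j$ is the greatest common divisor of the degrees of the $j$-dimensional subvarieties.  Linear sections show that $d_j$ divides $2^k$, so
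\begin{equation}\label{index}
d_j = 1 \quad \text{if and only if} \quad j < t(X).
\end{equation}
It remains to deal with the middle degree, where the answer is well known.

\begin{lemma}\label{middle}
If $X$ is very general, $k \ge 3$, and $m$ is even and positive, then the Hodge classes in $H^m(X,\ZZ)$ are the integer multiples of $h^{m/2}$.
\end{lemma}
\begin{proof}
The primitive part of $H^m(X,\QQ)$ is irreducible under monodromy \cite[Ch.~3]{voisin_book}, and for very general $X$ its Hodge classes form an invariant subspace.  It is purely of type $(m/2,m/2)$ only for quadrics, intersections of two quadrics, and cubic surfaces \cite{deligne}, so this subspace is zero.  Finally, $h^{m/2}$ is indivisible because $H_m(X,\ZZ) \to H_m(\PP^{N-1},\ZZ)$ is surjective.
\end{proof}

\begin{theorem}\label{classification}
Let $X$ be a very general complete intersection of $k \ge 3$ quadrics, of dimension $m \ge 5$.  The integral Hodge conjecture holds for $X$ if and only if $k = 3$ or $(k,m) = (4,6)$.
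\end{theorem}
\begin{proof}
By \eqref{index} and Lemma \ref{middle}, it holds if and only if
\[ t(m+k+1,\,k) \ge \lceil m/2 \rceil. \]
For $k = 3$ this is true by Proposition \ref{lang}.

For $k = 4$ and $m \ge 11$, the left-hand side is $\lceil (m-3)/2 \rceil$ by Theorem \ref{exact}, so it is false.  For $k = 4$ and smaller $m$, Proposition \ref{four} gives
\[ \begin{array}{c|cccccc}
m & 5 & 6 & 7 & 8 & 9 & 10 \\ \hline
t(m+5,4) & 2 & 3 & 3 & 3 & 4 & 4 \\
\lceil m/2 \rceil & 3 & 3 & 4 & 4 & 5 & 5
\end{array} \]
so it is true only for $m = 6$.

For $k = 5$ and $m = 6$ it is false by Proposition \ref{five}.  By the second inequality of Proposition \ref{monotone}, the left-hand side does not increase when we increase $k$ and keep $m$ fixed, so it is false in all the remaining cases.
\end{proof}

We end with some more precise statements about the failure.  \vspace\baselineskip

First, suppose that $k \ge 4$, $N \ge k \cdot 2^{k-2}$, and $X$ is very general.  By Theorem \ref{exact} the conjecture fails for $j$-cycles exactly when
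\[ N - 2^{k-1} \le 2j < m, \]
so the number of degrees in which it fails grows exponentially with $k$.  If moreover $2j + 2 < N - 2^{k-2}$ then $d_j = 2$.  Indeed, by Proposition \ref{lang} the first $k-1$ quadrics contain a common $(j+1)$-dimensional subvariety of odd degree, and intersecting it with the last gives a $j$-cycle on $X$ whose degree is twice an odd number.  On the other hand, in the situation of Theorem \ref{many} we have $d_j \ge N^\delta$ whenever $N^{1-\delta} \le j < m/2$.  If $k$ is about $N^\varepsilon$ with $\varepsilon < 1$, this covers all but a vanishing fraction of the even degrees above the middle.

Second, it is enough that a few of the equations be quadrics.  With $k \ge 4$ and $N \ge k \cdot 2^{k-2}$ as before, let $Y$ be a smooth complete intersection of $k$ very general quadrics and at most $2^{k-1} - k - 3$ other hypersurfaces, of any degrees.  Then $j = t(N,k)$ satisfies $2j \le N - 2^{k-1} + 1 < \dim Y$, and every $j$-dimensional subvariety of $Y$ has even degree, so the conjecture fails for $Y$.

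Third, there are counterexamples defined over $\QQ$.  Take any four quadratic forms with integer coefficients that are congruent to \eqref{fivefold} modulo an odd prime and cut out a smooth fivefold in $\PP^9$.  Such forms exist because a congruence class is Zariski dense.  By the second part of Proposition \ref{specialize}, this Fano fivefold contains no complex surface of odd degree, so the generator of its $H^6$ is not algebraic.

\end{document}
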